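\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\G}{{\bf G}_m}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\e}{\varepsilon}
\renewcommand{\l}{\lambda}
\newcommand{\s}{\sigma}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Two polynomials mod $Q$]
{On the multiplicative group generated by two polynomials in $\F_p[t]/Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the order of the group generated by two polynomials
$a,b\in\F_p[t]$ modulo a third one, and the degree of $\gcd(a^n-1,b^n-1)$.
In both problems we save a power over the trivial bound, apart from an
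explicit obstruction coming from the Frobenius map.
For typical $a$ and $b$, we obtain a formula for the degree of the greatest
common divisor with error $O(n^{3/4})$, valid for all $n$ prime to $p$ and
uniform in $p$.
The proofs use Wronskians of Hasse derivatives.
\end{abstract}

\maketitle

\section{Introduction}

Let $a$ and $b$ be multiplicatively independent elements of $\Z$ or of
$\F_p[t]$.
This note is about two closely related questions.
How large can $\gcd(a^n-1,b^n-1)$ be, and how small can the group generated
by $a$ and $b$ modulo $Q$ be?
Over $\Z$, the trivial estimates have been improved by an unbounded factor,
which leaves a wide gap to the known examples, see Varj\'u \cite{Var}.
One would like to save a power.
We have not achieved this over $\Z$, and nothing below is new for integers.
What we do is to solve the problem over $\F_p[t]$.

Here the answer must take a different form.
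If $q$ is a power of $p$, then every element of $\F_q$ that is not a root of
$ab$ is a common root of $a^{q-1}-1$ and $b^{q-1}-1$, so no saving is possible
for $n=q-1$.
We show that examples of this kind, and their twists, are the only
obstruction.
For typical $a$ and $b$, this leads to a formula.

\begin{thm}\label{th:formula}
Let $a,b\in\F_p[t]$ be non-constant polynomials of degree at most $d$ such
that $ab$ is squarefree and $\F_p(a,b)=\F_p(t)$.
Suppose that the identity is the only substitution $t\mapsto\alpha t+\beta$
over $\overline{\F}_p$, $\alpha\neq0$, that multiplies both $a$ and $b$ by
constants.
Then for all $n\in\Z_{\ge1}$ prime to $p$, we have
\[
\deg\gcd(a^n-1,b^n-1)
=\max_{q\in\{p,p^2,\ldots\}}\frac{\gcd(n,q-1)^2}{q}+O(n^{3/4}).
\]
The implied constant is effective and depends only on $d$.
\end{thm}

The hypotheses hold for $a=t$ and $b=t+1$.
In that case, the theorem counts the solutions of $x+1=y$ in a multiplicative
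subgroup of an arbitrary finite field.
Exponents divisible by $p$ need no separate treatment, because replacing $n$
by $pn$ raises the greatest common divisor to the $p$-th power.

Our second result concerns orders, and it needs no genericity assumption.
For $Q$ coprime to $ab$, let $\ord(Q)$ be the order of the subgroup of
$(\F_p[t]/Q)^\times$ generated by $a$ and $b$.

\begin{thm}\label{th:order}
For every $d$, there is $C$ with the following property.
Let $a,b\in\F_p[t]$ be of degree at most $d$ and multiplicatively independent
modulo constants.
Let $Q\in\F_p[t]$ be squarefree and coprime to $ab$, with $\deg Q\ge C$.
Then
\[
\ord(Q)\ge(\deg Q)^{2+1/1000},
\]
unless at least half of the roots of $Q$ lie in a single field with at most
$(\deg Q)^C$ elements.
\end{thm}

The exception cannot be omitted.
If $Q$ is the part of $t^q-t$ that is coprime to $ab$, then
$\deg Q\ge q-2d$ and $\ord(Q)\le(q-1)^2$.

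We turn to earlier work.
For integers, Bugeaud, Corvaja and Zannier \cite{BCZ} proved
$\log\gcd(a^n-1,b^n-1)=o(n)$.
Its extension to $S$-units implies $\ord(Q)/(\log Q)^2\to\infty$; this is
explained in \cite{Var}, where the result is extended further to almost
$S$-units.
Effective proofs of Vojta's conjecture, which contains these statements, have
recently been announced, see \cite{OAI} and the account in \cite{Lev26}.
As far as we know, they do not give a power saving, and we do not use them.

For polynomials in characteristic $0$, the greatest common divisor is bounded,
by a theorem of Ailon and Rudnick \cite{AR}.
Silverman \cite{Sil} showed that over a finite field its degree is at least
$cn$ for infinitely many $n$.
In the opposite direction, Corvaja and Zannier \cite{CZ13} proved a bound for
$S$-units in characteristic $p$, which in our setting reads
\begin{equation}\label{eq:CZ}
\deg\gcd(a^n-1,b^n-1)=O(n^{2/3}+n^2/p).
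\end{equation}
For linear $a$ and $b$, the exponent $2/3$ goes back to Garc\'ia and Voloch
\cite{GV}, and Heath-Brown and Konyagin \cite{HBK} obtained it by Stepanov's
method.
The bound \eqref{eq:CZ} is trivial once $n\ge p$, so it gives no information
when $p$ is fixed.
The same dependence on the characteristic appears in the recent
Szemer\'edi--Trotter theorem of Lewko \cite{Lew}.

Some related problems have been treated in all finite fields.
Bourgain and Chang \cite{BC} used sum-product estimates to bound Gauss sums
over subgroups that have small intersection with the subfields.
A.~Cochrane, T.~Cochrane and Spencer \cite{CCS} adapted Stepanov's method to
estimate sumsets of subgroups.
For irreducible $Q$, lower bounds on orders were given by Voloch \cite{Vol}.

We deduce the above results from two theorems about roots of unity on curves.
Let $k$ be an algebraically closed field of characteristic $p$.
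We identify $\G^2$ with $(k^\times)^2$ and write $\mu_n\subset k^\times$ for
the group of $n$-th roots of unity.
For $P\in\G^2$ and $m\in\Z$, we write $P^m$ or $[m]P$ for the coordinatewise
power.
A curve of degree at most $d$ is the zero set in $\G^2$ of an irreducible
polynomial of degree at most $d$ in each variable.
We call it \emph{non-degenerate} if no monomial $x^iy^j$ with
$(i,j)\neq(0,0)$ is constant on it.

\begin{thm}\label{th:roots}
Let $\cC\subset\G^2$ be a non-degenerate curve of degree at most $d$.
Let $n\in\Z_{\ge1}$ be prime to $p$, and let $1\le B\le n^{1/4}$.
Then one of the following holds.
\begin{itemize}
\item[(a)] $|\cC\cap\mu_n^2|=O(n/B)$.
\item[(b)] There are a power $q>1$ of $p$, a sign $\s\in\{\pm1\}$ and positive
integers $r,s=O(B)$ such that
\[
sn=r(q-\s).
\]
Moreover, all but $O(B^2)$ points $P\in\cC\cap\mu_n^2$ satisfy
$P^{\s q}=\eta P$ for some $\eta\in\G^2$ with $\eta\cC=[\s q]\cC$.
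\end{itemize}
The implied constants are effective and depend only on $d$.
\end{thm}

There are at most $2d^2$ such $\eta$, and the points in (b) may be thought of
as the $\F_q$-points of the corresponding twists of $\cC$.
Taking $B$ to be a large multiple of $1/\e$, we obtain a converse to
Silverman's construction for all $a,b$ that are independent modulo constants.
If $p\nmid n$ and $\deg\gcd(a^n-1,b^n-1)\ge\e n$, then $n=(r/s)(q\pm1)$ with
$r,s=O(1/\e)$, provided $n$ is large in terms of $\e$ and $d$.

For arbitrary finite subgroups, we have a similar statement with a smaller
saving.

\begin{thm}\label{th:groups}
Let $\cC\subset\G^2$ be a non-degenerate curve of degree at most $d$, and let
$G\subset\G^2$ be a finite subgroup.
Then one of the following holds.
\begin{itemize}
\item[(a)] $|\cC\cap G|=O(|G|^{1/2-1/2000})$.
\item[(b)] There is a power $q$ of $p$ with $1<q=O(|G|^7)$ such that all but
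$O(|G|^{1/2-1/2000})$ points $P\in\cC\cap G$ satisfy $P^q=\eta P$ for some
$\eta\in\G^2$ with $\eta\cC=[q]\cC$.
\end{itemize}
The implied constants are effective and depend only on $d$.
\end{thm}

We do not expect any of these exponents to be optimal.
For $n\le p^{3/4}$, the bound \eqref{eq:CZ} is better than ours.
The point of our results is that they hold for all $n$, and that they identify
the obstruction.

Before turning to the proofs of Theorems \ref{th:roots} and \ref{th:groups},
we derive the first two theorems from them.
In both derivations, $k=\overline{\F}_p$ and $\cC$ is the curve parametrized
by $(a,b)$.
It is non-degenerate and has degree at most $d$.
It is defined over $\F_p$, so $[q]\cC=\cC$ for every power $q$ of $p$.
Each of its points corresponds to at most $d$ values of $t$.

\begin{proof}[Proof of Theorem \ref{th:formula} assuming Theorem \ref{th:roots}]
Write $N$ for the number of distinct common roots of $a^n-1$ and $b^n-1$, and
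$N_q$ for the number of those that lie in $\F_q$.
The derivative of $a^n-1$ is $na^{n-1}a'$, and $a'\neq0$ because $a$ is
squarefree.
Hence the degree we want to estimate is $N+O(1)$.

Put $\delta=\gcd(n,q-1)$ and $e=(q-1)/\delta$.
Then $N_q$ counts the $t\in\F_q$ for which $a(t)$ and $b(t)$ are non-zero
$e$-th powers.
We detect this with the $e^2$ pairs of characters of order dividing $e$.
Since $ab$ is squarefree, Weil's bound \cite[Theorem 5.41]{LN} applies to each
non-trivial pair, and we get
\begin{equation}\label{eq:Weil}
N_q=q/e^2+O(q^{1/2})=\gcd(n,q-1)^2/q+O(q^{1/2}).
\end{equation}

If the maximum in the theorem exceeds $n^{3/4}$, then it is attained at some
$q\le n^{5/4}$.
Thus the lower bound follows from $N\ge N_q$ and \eqref{eq:Weil}.

For the upper bound, we apply Theorem \ref{th:roots} with $B=n^{1/4}$.
We may assume that item (b) holds, and then $q=O(n^{5/4})$.
Suppose $\eta\cC=[\s q]\cC=[\s]\cC$.
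The parametrization of $\cC$ is birational, so there is a M\"obius
transformation $\varphi$ with
\[
a\circ\varphi=(\eta_1a)^\s,\qquad b\circ\varphi=(\eta_2b)^\s.
\]
If $\s=-1$, then $\varphi$ maps the roots of both $a$ and $b$ to $\infty$,
which is impossible, as $a$ and $b$ are coprime.
So $\s=1$ and $\varphi$ fixes $\infty$.
By assumption, $\varphi$ is the identity and $\eta=(1,1)$.

It follows that all but $O(n^{1/2})$ points of $\cC\cap\mu_n^2$ satisfy
$P^q=P$.
If such a point is non-singular, then it comes from a unique $t$, and this $t$
lies in $\F_q$.
Therefore $N\le N_q+O(n^{1/2})$, and we conclude by \eqref{eq:Weil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:order} assuming Theorem \ref{th:groups}]
The lattice
\[
\{(i,j)\in\Z^2:a^ib^j\equiv1 \bmod Q\}
\]
has index $\ord(Q)$, which is prime to $p$ because $Q$ is squarefree.
The monomials with exponents in this lattice therefore cut out a group
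$G\subset\G^2$ of order $\ord(Q)$.
Every root of $Q$ gives a point of $\cC\cap G$.

Suppose $|G|<(\deg Q)^{2+1/1000}$.
Then $|G|^{1/2-1/2000}<(\deg Q)^{0.9995}$.
If $C$ is large enough, item (b) of Theorem \ref{th:groups} must hold, with
$q=O((\deg Q)^{15})$.
Moreover, at least half of the roots of $Q$ give points with $P^q\in HP$,
where $H=\{\eta:\eta\cC=\cC\}$.

For such a point, $[q]$ permutes the set $HP$, which has at most $2d^2$
elements.
So the corresponding root of $Q$ has degree at most $2d^3$ over $\F_q$.
All these roots lie in the extension of $\F_q$ of degree $(2d^3)!$.
\end{proof}

Theorem \ref{th:roots} is proved in Section \ref{sc:roots} and Theorem
\ref{th:groups} in Section \ref{sc:groups}.
We use the Wronskian method of Corvaja and Zannier \cite{CZ08,CZ13}, in the
framework of St\"ohr and Voloch \cite{SV}.
It is applied to differences of monomials, as is the subspace theorem in the
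work of Levin \cite{Lev19} and Varj\'u \cite{Var}.
In characteristic $p$, the Wronskian may need derivatives of very high order.
For Fermat curves and the linear systems of lines and conics, Garc\'ia and
Voloch \cite{GV} showed that this is governed by congruences for the exponent.
Our contribution is to exploit the highest power $q$ of $p$ at which such a
congruence occurs.
If $q$ is small, the Wronskian gives a good bound.
If $q$ is large, the congruence is a relation between $P$ and $P^q$, and
B\'ezout's theorem gives a good bound unless two curves coincide.

\subsection{Notation}

From now on, $\cC$ is a non-degenerate curve of degree at most $d$.
The constants implied by $O(\cdot)$ and $\ll$ depend only on $d$.
We write $K=k(\cC)$, and $x,y\in K$ for the coordinate functions.
The degree of a function is the number of its zeros on the smooth projective
model, so $\deg x,\deg y\le d$.
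We let $g$ be the genus of $K$ and $S$ the set of zeros and poles of $x$ and
$y$, and we put $\chi=2g-2+|S|$.
Then $0\le\chi\ll1$.
We write $K^q$ for the subfield of $q$-th powers, and $\ord_\nu$ for the order
of vanishing at a place $\nu$.

By B\'ezout's theorem, a polynomial of degree at most $d'$ in each variable
either vanishes on $\cC$ or has at most $2dd'$ zeros on it.
If $q$ is a power of $p$, then the equation of $[q]\cC$ is obtained from that
of $\cC$ by raising the coefficients to the $q$-th power.
In particular, a monomial has the same degree on both curves.

The group $\Stab\cC=\{\eta\in\G^2:\eta\cC=\cC\}$ is finite, since $\cC$ is not
a coset of a subtorus.
It is contained in $P^{-1}\cC\cap P'^{-1}\cC$ for all $P,P'\in\cC$, and these
two curves are distinct for suitable $P,P'$.
Hence it has at most $2d^2$ elements.

\section{Proof of Theorem \ref{th:roots}}\label{sc:roots}

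We begin by recalling what we need about Wronskians.
Let $z\in K$ be a separating variable, for example a local parameter at some
place.
We denote by $D_z^{(r)}$ the Hasse derivatives, which satisfy
$D_z^{(r)}z^l=\binom lr z^{l-r}$.
If $q$ is a power of $p$ and $r<q$, then $D_z^{(r)}$ is $K^q$-linear.

Let $f_1,\ldots,f_l\in K$ be linearly independent over $k$.
There is a lexicographically smallest sequence $0\le\e_1<\ldots<\e_l$ for
which
\[
W_z(f_1,\ldots,f_l)=\det\big(D_z^{(\e_i)}f_j\big)_{i,j}
\]
is non-zero.
This sequence does not depend on $z$, and it does not change when all $f_j$
are multiplied by the same $h\in K^\times$.
For any other separating variable $z'$, we have
\begin{align}
W_z(hf_1,\ldots,hf_l)&=h^l\,W_z(f_1,\ldots,f_l),\label{eq:W1}\\
W_{z'}(f_1,\ldots,f_l)&=(dz/dz')^{\e_1+\ldots+\e_l}\,W_z(f_1,\ldots,f_l).
\label{eq:W2}
\end{align}
These facts are \cite[Propositions 1.1 and 1.4]{SV}.

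The next proposition is a version of the estimate of Corvaja and Zannier in
which the orders of the derivatives appear as a parameter.

\begin{prp}\label{pr:wronskian}
Let $u,v\in K^\times$ have all their zeros and poles in $S$.
Let $L\ge2$ and $R\ge1$ be integers, and let $m_1=1,m_2,\ldots,m_M$ be the
$M=L^2$ monomials $u^iv^j$ with $0\le i,j<L$.
Suppose that the matrix $(D_z^{(r)}m_j)$, where $0\le r<R$ and $1\le j\le M$,
has rank $M$ for some separating variable $z$.
Then the number $N$ of places $\nu\notin S$ with $u(\nu)=v(\nu)=1$ satisfies
\[
N\le\frac{\deg u+\deg v}{L+1}+\chi R.
\]
\end{prp}

\begin{proof}
We consider the Wronskian of $m_2-1,\ldots,m_M-1$.
By the rank assumption, these functions are linearly independent and their
orders $\e_i$ are less than $R$.
So $E=\sum\e_i\le(M-1)R$.
For each place $\nu$, let $w_\nu$ be the order at $\nu$ of the Wronskian taken
with respect to a local parameter at $\nu$.
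By \eqref{eq:W2},
\[
\sum_\nu w_\nu=(2g-2)E.
\]

If $\nu\notin S$, then all entries of the determinant are regular at $\nu$,
so $w_\nu\ge0$.
If also $u(\nu)=v(\nu)=1$, then each $m_j-1$ is divisible by the local
parameter, and \eqref{eq:W1} gives $w_\nu\ge M-1$.

Now let $\nu\in S$.
By multilinearity, the Wronskian is a signed sum of $M$ determinants, each of
which is formed from all but one of $m_1,\ldots,m_M$.
Taking $r$ derivatives lowers the order of a function by at most $r$.
Therefore
\[
w_\nu\ge\sum_j\ord_\nu m_j-\max_j\ord_\nu m_j-E.
\]
When we sum over $\nu\in S$, the first term contributes $0$, and the sum of
the maxima is at most $(L-1)(\deg u+\deg v)$.
Altogether,
\[
(M-1)N\le\chi E+(L-1)(\deg u+\deg v),
\]
and we divide by $M-1=L^2-1$.
\end{proof}

We verify the rank condition by looking at a single place.

\begin{lem}\label{lm:rank}
Let $q\ge1$ be a power of $p$, and let $z$ be a local parameter at a place
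$\nu$.
Let $f_1,\ldots,f_M\in K^\times$ be functions whose orders at $\nu$ are
pairwise incongruent modulo $pq$.
Let $\rho$ be the largest number of these orders that lie in one residue class
modulo $q$.
Then $\rho\le p$, and the matrix $(D_z^{(r)}f_j)$, where $0\le r<\rho q$ and
$1\le j\le M$, has rank $M$.
\end{lem}

\begin{proof}
It is clear that $\rho\le p$, so the derivatives in question are
$K^{pq}$-linear.
Multiplying the $f_j$ by constants and powers of $z^{pq}$, we may assume
$f_j=z^{l_j}+\ldots$ with $l_j\ge0$.
Then $z^{r-l_j}D_z^{(r)}f_j$ is regular at $\nu$, and its value there is
$\binom{l_j}{r}$.
It is thus enough to show that the functions $l\mapsto\binom lr$ for
$r<\rho q$ span all $\F_p$-valued functions on $\{l_1,\ldots,l_M\}$.

For $0\le r_0<q$ and $0\le r_1<\rho$, Lucas's theorem gives
\[
\binom{l}{r_0+qr_1}\equiv\binom{l}{r_0}\binom{\lfloor l/q\rfloor}{r_1}\mod p.
\]
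As $r_0$ varies, the first factor spans all functions of $l\bmod q$.
As $r_1$ varies, the second factor spans all polynomials of degree less than
$\rho$ in $\lfloor l/q\rfloor\bmod p$.
Each class modulo $q$ contains at most $\rho$ of the $l_j$, and these have
distinct values of $\lfloor l_j/q\rfloor\bmod p$.
The claim follows by Lagrange interpolation on each class.
\end{proof}

The case that is out of reach of both the Wronskian and B\'ezout's theorem is
dealt with by the following result.
We prove it after showing how it is used.

\begin{prp}\label{pr:equal}
Let $r,m$ be non-zero integers, let $q>|r|$ be a power of $p$, and suppose
$[r]\cC=[mq]\cC$.
Write $|r|=p^\alpha r'$ and $|m|=p^\beta m'$ with $r',m'$ prime to $p$.
Put $q'=p^{\beta-\alpha}q$, and let $\s$ be the sign of $rm$.
Then $q'>1$ is a power of $p$, and $r'=m'$.

Moreover, among the points $P\in\cC$ with $P^r=P^{mq}$, all but at most
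$2d^2r^2$ satisfy $P^{\s q'}=\eta P$ for some $\eta$ with
$\eta\cC=[\s q']\cC$.
\end{prp}

\begin{proof}[Proof of Theorem \ref{th:roots} assuming Proposition \ref{pr:equal}]
Write $N=|\cC\cap\mu_n^2|$.
We have $N\le\deg x^n\le dn$, so we may assume that $n$ is large in terms of
$d$ and that $B\ge2$.
We may also assume that $B$ is an integer.

Fix $\nu\in S$.
The statement is invariant under automorphisms of $\G^2$.
Applying one that is given by a matrix in $\GL_2(\Z)$ with entries $O(1)$, and
enlarging $d$, we arrange that
\[
e:=\ord_\nu x>0,\qquad\ord_\nu y=0.
\]
Put $f=\ord_\nu(y-y(\nu))$.
Then $1\le e,f\le d$.
Let $u=x^n$ and $v=y^n$.
Since $p\nmid n$, the order of $v-v(\nu)$ is also $f$.

The functions $u^i(v-v(\nu))^j$ for $0\le i,j<B$ have the same span over $k$
as the monomials $u^iv^j$.
Their orders at $\nu$ are the numbers
\begin{equation}\label{eq:orders}
ien+jf,\qquad 0\le i,j<B,
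\end{equation}
which are distinct, because $n>dB$.
Let $q\ge1$ be the largest power of $p$ modulo which two of these numbers are
congruent.
Let $\rho$ be the largest number of them in one class modulo $q$.
By Lemma \ref{lm:rank} and Proposition \ref{pr:wronskian},
\begin{equation}\label{eq:first}
N\ll n/B+\rho q.
\end{equation}

Suppose first that $q<2dB^2$.
For fixed $i$, the values of $j$ for which \eqref{eq:orders} lies in a given
class modulo $q$ are at least $q/d$ apart.
Hence $\rho\le B(1+Bd/q)$, and $\rho q\ll B^3\le n/B$.
So item (a) holds.

From now on, $q\ge2dB^2$.
Consider the lattice
\[
\{(i,j)\in\Z^2:ien+jf\equiv0 \bmod q\}.
\]
By the choice of $q$, it has a non-zero element in the box $(-B,B)^2$.
If $(i,j)$ and $(i',j')$ are two of its elements in this box, then $q$ divides
$f(i'j-ij')$, whose absolute value is less than $q$.
So all its elements in the box are integer multiples of one of them, say
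$(i_0,j_0)$, with $i_0\ge0$.
We put $h=\max(i_0,|j_0|)$.
Then $1\le h<B$ and $\rho\le2B/h$, so \eqref{eq:first} becomes
\begin{equation}\label{eq:small-q}
N\ll n/B+qB/h.
\end{equation}

Put $s=i_0e$ and $r=j_0f$.
These are at most $dh<q$ in absolute value, they are not both $0$, and $q$
divides $sn+r$.
As $p\nmid n$, neither of them is $0$.
Thus
\[
sn+r=mq\qquad\text{with}\qquad1\le m\ll hn/q,
\]
and every $P\in\mu_n^2$ satisfies $P^r=P^{mq}$.

Suppose $[r]\cC\neq[mq]\cC$.
The curve $[q]\cC$ has degree at most $d$, so its image $[mq]\cC$ under $[m]$
has degree at most $md$.
We substitute $(x^r,y^r)$ in the equation of this image and clear
denominators.
We obtain a polynomial of degree at most $|r|md$ in each variable, which
vanishes on $\cC\cap\mu_n^2$ but not on $\cC$.
By B\'ezout's theorem,
\begin{equation}\label{eq:large-q}
N\ll|r|m\ll h^2n/q.
\end{equation}
We have
\[
\min(qB/h,\,h^2n/q)\le(Bhn)^{1/2}\le Bn^{1/2}\le n/B,
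\]
so \eqref{eq:small-q} and \eqref{eq:large-q} together give item (a).

It remains to consider the case $[r]\cC=[mq]\cC$, where Proposition
\ref{pr:equal} applies.
In its notation,
\[
sn=mq-r=p^\alpha r'(q'-\s).
\]
Since $p\nmid n$, the number $s'=s/p^\alpha$ is an integer, and
$s'n=r'(q'-\s)$.
We have $r',s'\le dB$, and the number of excluded points in the proposition is
$O(B^2)$.
This is item (b), with $q',r',s'$ in the roles of $q,r,s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:equal}]
As $p^\alpha\le|r|<q$, the number $q'$ is a power of $p$ greater than $1$.
Put $\cC'=[\s q']\cC$.
The maps $[\pm p^\alpha]$ are bijections of $\G^2$.
Hence $[r']\cC=[m']\cC'$, and $P^r=P^{mq}$ is equivalent to
$P^{r'}=P^{\s m'q'}$.

For a non-degenerate curve $\cD$, let $\iota(\cD)$ be the degree of the first
coordinate function on $\cD$ divided by $|\Stab\cD|$.
This is a positive number.
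Neither the numerator nor the denominator changes under inversion or under
$[q']$, so $\iota(\cC')=\iota(\cC)$.

We claim that $\iota([l]\cD)=l\,\iota(\cD)$ for all positive $l$ prime to $p$.
Put $H=\Stab\cD$.
The map $[l]$ is an unramified Galois cover of $\G^2$ with group $\mu_l^2$,
and the components of the preimage of $[l]\cD$ are the curves $\zeta\cD$ for
$\zeta\in\mu_l^2$.
This has two consequences.
First, the map $\cD\to[l]\cD$ has degree $|H\cap\mu_l^2|$.
Second, $\theta^l$ stabilizes $[l]\cD$ if and only if $\theta\cD=\zeta\cD$ for
some $\zeta\in\mu_l^2$, so $\Stab([l]\cD)=[l]H$.
Thus, in passing from $\cD$ to $[l]\cD$, the numerator of $\iota$ is
multiplied by $l/|H\cap\mu_l^2|$ and the denominator is divided by
$|H\cap\mu_l^2|$.
This proves the claim.

It follows that $r'\iota(\cC)=m'\iota(\cC')$, and so $r'=m'$.
Now let $P\in\cC$ satisfy $P^{r'}=P^{\s r'q'}$.
Then $\eta=P^{\s q'-1}$ lies in $\mu_{r'}^2$, and $\eta P=P^{\s q'}\in\cC'$.
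In other words, $P\in\cC\cap\eta^{-1}\cC'$.
There are at most $r^2$ choices for $\eta$, and each one with
$\eta\cC\neq\cC'$ accounts for at most $2d^2$ points.
\end{proof}

\section{Proof of Theorem \ref{th:groups}}\label{sc:groups}

We follow the same strategy.
The difference is that the congruence for the integer $n$ is replaced by a
congruence for a matrix, and we need two places to find it.

For a row vector $\l=(i,j)$, we write $X^\l=x^iy^j$.
For an integer $2\times2$ matrix $A$, we denote by $[A]$ the endomorphism of
$\G^2$ whose coordinates are the monomials given by the rows of $A$.
Thus $[A'][A]=[A'A]$.
We write $|A|$ for the largest absolute value of an entry.

For $\nu\in S$, put $\xi_\nu=(\ord_\nu x,\ord_\nu y)$.
These vectors sum to $0$, and they span $\R^2$ because $\cC$ is
non-degenerate.
We fix $\nu_1,\nu_2\in S$ such that
\[
\Delta_0=\det(\xi_{\nu_1},\xi_{\nu_2})\neq0.
\]
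Note that $|\Delta_0|\ll1$.

The order of $G$ is prime to $p$, and it is equal to the index of the lattice
\[
\Lambda=\{\l\in\Z^2:X^\l=1\text{ on }G\}.
\]
We write
\[
N=|\cC\cap G|,\qquad n=|G|^{1/2},\qquad B=n^{1/1000},\qquad
L=\lceil B^2\rceil.
\]
Item (a) of the theorem says $N\ll n/B$.
We may assume that $n$ is large in terms of $d$.

Let $\l_1,\l_2$ be a reduced basis of $\Lambda$, so that $|\l_1|\le|\l_2|$ and
$|\l_1||\l_2|\ll n^2$.
Let $A$ be the matrix with these rows, and put $u=X^{\l_1}$ and $v=X^{\l_2}$.
If $|\l_1|\le n/B$, then $N\le\deg u\ll n/B$.
We therefore assume $|\l_1|>n/B$, which gives
\begin{equation}\label{eq:A}
n/B\ll|A|\ll Bn.
\end{equation}

\begin{lem}\label{lm:matrix}
Let $q\ge n^{1/2}$ be a power of $p$.
Suppose that the monomials $u^iv^j$ for $0\le i,j<L$ are linearly dependent
over $K^q$.
Then there are an integer $D\neq0$ and integer matrices $A_0,A_1$ such that
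\[
DA=A_0-qA_1,\qquad|D|\ll L^6,\qquad|A_0|\ll L^7.
\]
Moreover, $\det A_0\neq0$ and $q\ll L^7n$.
\end{lem}

\begin{proof}
We use repeatedly that functions whose orders at a place are pairwise
incongruent modulo $q$ are linearly independent over $K^q$.

Fix $\nu\in\{\nu_1,\nu_2\}$ with a local parameter $z$.
Two of the monomials have congruent orders at $\nu$.
Write their ratio as $w^h$, where $1\le h<L$ and $w=u^iv^j$ with $i,j$
coprime.
Put $q_0=q/\gcd(q,h)$.
Then $q_0>q/L$ and $\ord_\nu w=q_0c$ for some integer $c$.
Choose $\tilde w=u^{i'}v^{j'}$ with $ij'-i'j=\pm1$ and $|i'|,|j'|\le L$.
Then $u$ and $v$ are monomials in $w$ and $\tilde w$ with exponents of absolute
value at most $L$.
After multiplying our linear relation by $(w\tilde w)^{2L^2}$, we see that the
functions $\tilde w^lw^m$ for $0\le l,m\le4L^2$ are linearly dependent over
$K^{q_0}$.

The function $w_1=wz^{-q_0c}$ is a unit at $\nu$.
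We claim that
\[
f:=\ord_\nu(w_1-w_1(\nu))\ll1.
\]
We have $w=X^\l$ for a primitive element $\l$ of $\Lambda$.
The index of $\Lambda$ is prime to $p$, so $\l\notin p\Z^2$.
Write $w=w_0^{p^s}$ with $w_0\notin K^p$.
Then $p^s$ divides $\xi_{\nu_1}\cdot\l$ and $\xi_{\nu_2}\cdot\l$, hence it
divides $\Delta_0$.
In particular, $p^s\ll1$ and $p^s<q_0$.
The unit $w_2=w_0z^{-q_0c/p^s}$ therefore satisfies
$dw_2/w_2=dw_0/w_0\neq0$.
The poles of this differential are simple and lie in $S$, so its order at
$\nu$ is at most $\chi$.
It follows that $\ord_\nu(w_2-w_2(\nu))\le\chi+1$.
Since $w_1=w_2^{p^s}$, the claim is proved.

The functions $\tilde w^l(w_1-w_1(\nu))^m$ for $0\le l,m\le4L^2$ have the same
span over $K^{q_0}$ as the $\tilde w^lw^m$, so they are also linearly
dependent.
Comparing orders, we find $(l,m)\neq(0,0)$ with $|l|,|m|\le4L^2$ and
\[
l\ord_\nu\tilde w\equiv mf\mod q_0.
\]
Here $l\neq0$, for otherwise $q_0\le|mf|\ll L^2$.
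As $\ord_\nu w\equiv0\bmod q_0$, both $l\ord_\nu u$ and $l\ord_\nu v$ are
congruent modulo $q_0$ to integers of size $O(L^3)$.
Put $D_\nu=lq/q_0$.
Then $0<|D_\nu|\ll L^3$, and $D_\nu\,\xi_\nu\cdot\l_1$ and
$D_\nu\,\xi_\nu\cdot\l_2$ are congruent modulo $q$ to integers of size
$O(L^4)$.

We take $D=\Delta_0D_{\nu_1}D_{\nu_2}$.
By Cramer's rule, the entries of $DA$ are congruent modulo $q$ to integers of
size $O(L^7)$.
This defines $A_0$ and $A_1$.
We have $\det A_0\equiv\pm D^2|G|\bmod q$, and this residue is not $0$, because
$0<D^2<q$ and $p\nmid|G|$.
Finally, \eqref{eq:A} shows that $|DA|>|A_0|$.
So $A_1\neq0$, and $q\le|DA|+|A_0|\ll L^7n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:groups}]
The $L^2$ monomials $u^iv^j$ are linearly dependent over $K$.
By Lemma \ref{lm:matrix}, there is a largest power $q\ge1$ of $p$ such that
they are dependent over $K^q$.

Let $z$ be a local parameter at some place.
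Then $1,z,\ldots,z^{pq-1}$ is a basis of $K$ over $K^{pq}$, and we expand the
monomials in this basis.
We perform Gaussian elimination, always taking as pivot the term of smallest
order in the current function.
This gives a basis of their span over $K^{pq}$ that consists of $L^2$
functions with pairwise incongruent orders modulo $pq$.
Lemma \ref{lm:rank} applies to this basis with $\rho\le L^2$.
By $K^{pq}$-linearity, its conclusion also holds for the monomials.
Proposition \ref{pr:wronskian} and \eqref{eq:A} now give
\[
N\ll Bn/L+L^2q\ll n/B+L^2q.
\]

Hence item (a) holds unless $q\ge n/(BL^2)$, which we assume from now on.
We take $D$, $A_0$ and $A_1$ from Lemma \ref{lm:matrix}.
Then $|A_1|\ll L^6Bn/q\ll L^9$.
The rows of $DA$ lie in $\Lambda$, so
\begin{equation}\label{eq:relation}
[A_0]P=[A_1][q]P\qquad\text{for all }P\in G.
\end{equation}

The set $[A_1][q]\cC$ is contained in a curve $\cD$ of degree $O(L^9)$.
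If $A_1$ is non-singular, we take $\cD=[A_1][q]\cC$, and otherwise we take
$\cD$ to be a subtorus.
If $[A_0]\cC\neq\cD$, then we pull back the equation of $\cD$ by $[A_0]$, and
B\'ezout's theorem gives $N\ll L^{16}\ll n/B$.
So we may assume $[A_0]\cC=\cD$.
Then $\cD$ is non-degenerate, $A_1$ is non-singular and
\begin{equation}\label{eq:curves}
[A_0]\cC=[A_1][q]\cC=\cD.
\end{equation}

Our next aim is to replace the matrices by scalars.
The function
\[
\|\l\|=\sum_{\nu\in S}\max(0,\xi_\nu\cdot\l)
\]
is a norm on $\R^2$ whose unit ball is a polygon.
For $\l\in\Z^2$, it is the degree of $X^\l$ on $\cC$, and also on $[q]\cC$.
Let $\delta_0$ and $\delta_1$ be the degrees of the maps $\cC\to\cD$ and
$[q]\cC\to\cD$ given by $[A_0]$ and $[A_1]$.
Computing the degree of $X^\l$ on $\cD$ in two ways, we get
\[
\|\l A_0\|/\delta_0=\|\l A_1\|/\delta_1.
\]
This means that $(\delta_0/\delta_1)A_0^{-1}A_1\in\GL_2(\Q)$ preserves a
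polygon, so it has finite order.
The order of such a matrix divides $12$.

Put $\Delta=\det A_0$ and $E=\Delta A_0^{-1}A_1$.
Then $E$ is an integer matrix with $|E|\ll L^{16}$, and $E^{12}$ is a scalar
matrix $mI$ with $1\le m\ll L^{192}$.
We apply $[\Delta A_0^{-1}]$ to \eqref{eq:relation} and \eqref{eq:curves}.
We find that the commuting endomorphisms $[\Delta]$ and $[E][q]$ agree on $G$
and map $\cC$ onto the same curve.
The same is then true for their twelfth iterates.
With $r=\Delta^{12}\ll L^{168}$, this reads
\[
[r]\cC=[mq^{12}]\cC,\qquad P^r=P^{mq^{12}}\quad\text{for all }P\in G.
\]

We have $r<q^{12}$, so Proposition \ref{pr:equal} applies with $\s=1$.
The number of excluded points is $O(L^{336})$, which is $O(n/B)$.
The power of $p$ that the proposition provides satisfies
\[
q'\le mq^{12}\ll L^{276}n^{12}\ll|G|^7.
\]
Thus item (b) holds.
\end{proof}

\end{document}
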